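\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\perc}{\mathrm{perc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\etaKL}{\eta_{\rm KL}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\one}{\mathbf{1}}

\title{Information percolation beyond binary labels:\\ flows of characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
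\maketitle

\begin{abstract}
We strengthen the information-percolation bound of Polyanskiy and Wu for labels that take more than two values. Each edge is open to a random set of Fourier characters, and the information between distant labels is at most the probability that the open characters support a flow.

For angular synchronization on any graph this gives a percolation bound whose parameter is one minus the geometric mean of the noise density. For weak noise-limited signals it gains a factor of two over the contraction coefficient, and for wrapped Cauchy noise it locates the threshold on every tree. For the ferromagnetic three-state Potts model with second eigenvalue $\lambda$, we prove that reconstruction on an arbitrary tree is possible if and only if percolation with parameter $\lambda^2$ survives. The same criterion holds for a family of channels on every cyclic group. For $k$ labels on bounded-degree graphs we gain a factor of order $\log k$, which is best possible.
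\end{abstract}

\tableofcontents

\section{Introduction}

The method of Polyanskiy and Wu~\cite{PW} and of Abbe and Boix~\cite{AB} reduces an inference problem on a graph to a percolation problem. Let the vertices carry independent uniform labels from a finite group $\Gamma$. Let each edge report the difference of its two labels through a channel with KL contraction coefficient $\eta$. The main theorem of~\cite{PW} then gives
\begin{equation}\label{eq:PW}
I(X_u;X_S,Y)\le \perc_\eta(u,S)\log|\Gamma|,
\end{equation}
where $\perc_p(u,S)$ is the probability that $u$ is joined to the vertex set $S$ in bond percolation with parameter $p$.

For the binary symmetric channel, \eqref{eq:PW} finds the threshold on trees. For larger alphabets it is wasteful, because an open edge gives away the whole difference. At low signal-to-noise ratio the loss is a factor $3/2$ for three labels, a factor $2$ for angles, and a factor of order $\log k$ for $k$ labels. Abbe and Boix~\cite{AB19} asked for an extension of their path bounds to larger groups.

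We let an edge be open to some characters of $\Gamma$ and closed to others, and we replace open paths by open flows (Theorem~\ref{thm:flow}). The bound \eqref{eq:PW} remains available as a special case. There are three main consequences.
\begin{itemize}
\item For angles with noise density $w$, on any graph, the percolation parameter can be taken to be $1-\exp\int\log w$ (Theorem~\ref{thm:circle}).
\item For the ferromagnetic three-state Potts channel on any locally finite tree, the information about the root is within constant factors of the connection probability in $\lambda^2$-percolation (Theorem~\ref{thm:tree}). The threshold for this channel was determined only recently, on regular and Poisson trees~\cite{OAI3}. Our result covers all trees, including critical ones and those of unbounded degree. It extends to one family of channels on $\Z_k$ for each $k$.
\item For the $k$-state Potts channel on any graph of maximum degree $\Delta$, information decays exponentially when $\Delta(k-1)\lambda^2\le\log k$ (Proposition~\ref{prop:k}).
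\end{itemize}

Section~\ref{sec:basic} proves the bound for abelian groups. Section~\ref{sec:general} gives a version for arbitrary labels and channels and deduces the counterpart of \eqref{eq:PW}. Section~\ref{sec:app} contains the applications. Appendix~\ref{app:eta} computes the contraction coefficients used for comparison. Appendix~\ref{app:comp} discusses earlier work and the limits of the method.

\section{Information--flow bound (basic version)}\label{sec:basic}

Let $\Gamma$ be a compact metrizable abelian group with dual group $\hG$, both written additively. Write $\chi_j$ for the character indexed by $j\in\hG$. For $\Gamma=\Z_k$ we have $\hG=\Z_k$ and $\chi_j(x)=e^{2\pi\mathrm{i} jx/k}$. For the circle $\T$ we have $\hG=\Z$ and $\chi_j(x)=e^{\mathrm{i}jx}$.

Let $G=(V,E)$ be a finite graph without loops, with each edge $e$ oriented from $e^-$ to $e^+$. The labels $X_v$ are independent and uniform on $\Gamma$. We observe
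\begin{equation}\label{eq:model}
Y_e=X_{e^+}-X_{e^-}+Z_e ,\qquad e\in E,
\end{equation}
where the $Z_e$ are independent of each other and of $X$. Fix $S\subset V$ and $u\notin S$. For $A\subset\hG$ put
\[
I_A=1-\inf \E\Big|1-\sum_{c\in A}\chi_c(X_u)\,g_c(X_S,Y)\Big|^2 ,
\]
where the infimum is over finite sums with bounded measurable $g_c$. This quantity increases with $A$. For a single character it equals
\[
I_c=\E\big|\E[\chi_c(X_u)\mid X_S,Y]\big|^2 .
\]
For finite $\Gamma$, the sum $\sum_{c\ne0}I_c$ is the $\chi^2$-information between $X_u$ and $(X_S,Y)$.

For a labeling $j\in\hG^E$ let $\dv j(v)=\sum_{e^-=v}j_e-\sum_{e^+=v}j_e$. We call $j$ a \emph{flow of charge $c$} if $\dv j(u)=c$ and $\dv j(v)=0$ for all $v\notin S\cup\{u\}$.

A random set $B\subset\hG$, taking finitely many values, is \emph{admissible} for a noise variable $Z$ if there are complex random variables $(U_j)_{j\in \hG}$, functions of $B$, such that
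\begin{equation}\label{eq:adm}
U_j=0\ \text{ when } j\notin B,\qquad
\E U_j=\E\chi_j(Z),\qquad
\E\Big|\sum_j a_jU_j\Big|^2\le\E\Big|\sum_j a_j\chi_j(Z)\Big|^2
\end{equation}
for all finitely supported coefficients $a$. The deterministic set $B=\hG$ is always admissible, with $U_j=\E\chi_j(Z)$. Given sets $B_e$, a labeling $j$ is \emph{open} if $j_e\in B_e$ for every edge $e$.

\begin{theorem}\label{thm:flow}
Examine the edges one at a time, drawing for each edge $e$ a set $B_e$ from a law that is admissible for $Z_e$. The next edge and its law may depend on the sets already drawn. Then, for every $A\subset\hG$,
\[
I_A\le\PP[\text{there is an open flow with charge in }A].
\]
\end{theorem}

\begin{remark}
For $\Gamma=\Z_2$ and flip probability $\delta$, Lemma~\ref{lem:cuts} below gives $B=\hG$ with probability $(1-2\delta)^2$, and $B=\{0\}$ otherwise. An open flow of nonzero charge then exists exactly when an open path does. So we recover the binary bound of~\cite{PW,AB}.
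\end{remark}

The proof eliminates edges one at a time. We state the elimination step for several edges at once, since Section~\ref{sec:tree} needs this. For $F\subset E$ and $j\in\hG^F$ write $\chi_j(Z)=\prod_{e\in F}\chi_{j_e}(Z_e)$. For $\cJ\subset\hG^F$ let
\[
Q(\cJ)=1-\inf\big\{\E|1-h|^2:\ h\in\operatorname{span}\{\chi_j(Z):j\in\cJ\}\big\}.
\]
Then $Q$ is monotone and $Q(\emptyset)=0$. If $F$ is empty, $Q(\cJ)$ is the indicator that $\cJ$ is nonempty.

\begin{lemma}\label{lem:step}
Let $F\subset E$, $\cI\subset\hG^F$ and $\cJ\subset\hG^E$, with $j|_F\in\cI$ for all $j\in\cJ$. Let $B\subset\cI$ be a random set with finitely many values, and let $(U_i)_{i\in\cI}$ be functions of $B$ that satisfy \eqref{eq:adm} for the characters $\chi_i(Z)$, $i\in\cI$. Then
\[
Q(\cJ)\le\E\,Q(\cJ^B),\qquad\text{where }\ \cJ^B=\{j|_{E\setminus F}:\ j\in\cJ,\ j|_F\in B\}.
\]
\end{lemma}

\begin{proof}
Take $B$ independent of $Z$. Given a finite sum $h=\sum_{j\in\cJ}a_j\chi_j(Z)$, put
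\[
h'=\sum_{j\in\cJ}a_j\,U_{j|_F}\,\chi_{j|_{E\setminus F}}(Z).
\]
Condition on $Z_{E\setminus F}$. Then $h$ is a linear combination of the $\chi_i(Z)$, $i\in\cI$, and $h'$ is the same combination of the $U_i$. By \eqref{eq:adm}, $\E h'=\E h$ and $\E|h'|^2\le\E|h|^2$. Hence $\E|1-h'|^2\le\E|1-h|^2$.

For fixed $B$, the function $h'$ lies in the span that defines $Q(\cJ^B)$. So $\E|1-h|^2\ge1-\E Q(\cJ^B)$. Now take the infimum over $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\mathcal F_A$ be the set of flows with charge in $A$. We claim that
\begin{equation}\label{eq:IQ}
I_A=Q(\mathcal F_A).
\end{equation}
Trigonometric polynomials are dense in $L^2(X_S,Y)$, so we may restrict the $g_c$ to them. For $c\in A$, $t\in\hG^S$ and $j\in\hG^E$, \eqref{eq:model} gives
\[
\chi_c(X_u)\,\chi_t(X_S)\,\chi_j(Y)=\chi_j(Z)\,\chi_{\zeta}(X),\qquad \zeta=c\one_u+t-\dv j .
\]
Since $X$ is uniform and independent of $Z$, the terms with $\zeta\ne0$ are orthogonal to the constant $1$ and to the terms with $\zeta=0$. Dropping them can only decrease the error. Some $t$ makes $\zeta=0$ exactly when $j$ is a flow of charge $c$. This proves \eqref{eq:IQ}.

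Now apply Lemma~\ref{lem:step} to the edges in the order in which they are examined. When no edge is left, the remaining set of labelings is nonempty exactly when some flow in $\mathcal F_A$ is open.
\end{proof}

\subsection{Admissible sets, and tightness of the bound}

Write $\lambda_j=\E\chi_j(Z)$. By \eqref{eq:adm} and Cauchy--Schwarz, every admissible set satisfies
\begin{equation}\label{eq:marg}
\PP[j\in B]\ge|\lambda_j|^2 .
\end{equation}
If $G$ is a path from $u$ to a single vertex of $S$, then $I_c=\prod_e|\E\chi_c(Z_e)|^2$. So Theorem~\ref{thm:flow} is exact on paths whenever \eqref{eq:marg} is an equality.

Our first construction works for every noise law. The second attains \eqref{eq:marg} for all $j$ simultaneously.

\begin{lemma}\label{lem:onesided}
Let $\emptyset\neq J\subset\hG\setminus\{0\}$ and $p=1-\inf\{\E|1-h|^2: h\in\operatorname{span}\{\chi_j(Z):j\in J\}\}$. The set that equals $\hG$ with probability $p$, and $\hG\setminus J$ otherwise, is admissible.
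\end{lemma}

\begin{proof}
Let $a$ be the projection of $1$ onto the closure of this span in $L^2(Z)$. Then $a$ and $1-a$ are orthogonal, with squared norms $p$ and $1-p$. Put $U_j=\langle\chi_j,a\rangle/p$ on the first outcome and $U_j=\langle\chi_j,1-a\rangle/(1-p)$ on the second, omitting an outcome of probability zero. The second value vanishes for $j\in J$. The mean is $\langle\chi_j,1\rangle=\lambda_j$. The last condition in \eqref{eq:adm} is Bessel's inequality.
\end{proof}

\begin{lemma}\label{lem:cuts}
Let $\Gamma$ be finite. Suppose that there are weights $m_C\ge0$ such that, for all $i,j\in\hG$,
\[
\lambda_{i-j}=e^{-d(i,j)},\qquad d(i,j)=\sum_{C\subset\hG}m_C\,|\one_C(i)-\one_C(j)| .
\]
Activate each cut $C$ independently with probability $1-e^{-2m_C}$. Let $B$ consist of the elements that no active cut separates from $0$. Then $B$ is admissible, and
\begin{equation}\label{eq:pair}
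\PP[i,j\in B]=\lambda_i\lambda_j\lambda_{i-j},\qquad\text{in particular}\quad\PP[j\in B]=\lambda_j^2 .
\end{equation}
\end{lemma}

\begin{proof}
A cut that does not keep $0,i,j$ together separates exactly two of the three pairs. Such cuts therefore have total weight $\frac12(d(0,i)+d(0,j)+d(i,j))$, which gives \eqref{eq:pair}. Put $U_j=\one\{j\in B\}/\lambda_j$. Then $\E U_j=\lambda_j$ and $\E U_iU_j=\lambda_{i-j}=\E\chi_i(Z)\overline{\chi_j(Z)}$. So \eqref{eq:adm} holds with equality.
\end{proof}

We use two examples on $\Z_k$.
\begin{itemize}
\item \emph{Potts noise} with $0<\lambda<1$. Here $Z=0$ with probability $\lambda$, and $Z$ is uniform otherwise, so $\lambda_j=\lambda$ for $j\ne0$. The cuts are the singletons, each of weight $\frac12\log(1/\lambda)$.
\item \emph{Cyclic noise} with $0<r<1$. Here $\lambda_j=r^{|j|}$, where $|j|$ is the distance from $0$ on the $k$-cycle. The cuts are the $k$ arcs of $\lfloor k/2\rfloor$ consecutive points, each of weight $\frac12\log(1/r)$. Exactly $2|i-j|$ of them separate $i$ from $j$. The identity $\E U_iU_j=\lambda_{i-j}$ shows that $\lambda$ is positive definite, so this noise law exists.
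\end{itemize}
For $k=2$ and $k=3$, cyclic noise is Potts noise with $\lambda=r$. Its analogue on $\T$, with $\lambda_j=r^{|j|}$ for $j\in\Z$, is the wrapped Cauchy law.

\section{General version: random subspaces}\label{sec:general}

The elimination step needs neither a group nor independent labels. An erasure channel reveals a random \emph{algebra} of functions of its input. What the argument uses is only a random \emph{linear space}.

Let $X$ be any random variable, and let $Y_1,\dots,Y_m$ be conditionally independent given $X$. Let $\cG_w$ be a linear space of bounded measurable functions of $Y_w$. A \emph{subspace model} for $\cG_w$ consists of a finitely valued random variable $B$, linear spaces $V_b$ of bounded functions of $X$, and linear maps $L_b:\cG_w\to V_b$ such that, for all $x$ and all $g\in\cG_w$,
\begin{equation}\label{eq:sub}
\E[L_Bg(x)]=\E[g(Y_w)\mid X=x],\qquad \E|L_Bg(x)|^2\le\E[|g(Y_w)|^2\mid X=x].
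\end{equation}
For linear spaces of functions, $VV'$ denotes the span of all products. For square-integrable $f=f(X)$, let
\[
\|f\|_V^2=\sup_{h\in V}\big(2\operatorname{Re}\E[\bar fh]-\E|h|^2\big).
\]
This is the squared norm of the projection of $f$ onto the closure of $V$.

\begin{theorem}\label{thm:general}
Draw $B_1,\dots,B_m$ from subspace models for $\cG_1,\dots,\cG_m$, independently of $(X,Y)$, in an order and from models that may be chosen adaptively. For every linear space $H$ of bounded functions of $X$,
\[
\|f\|^2_{H\cG_1\cdots\cG_m}\le\E\,\|f\|^2_{HV_{B_1}\cdots V_{B_m}} .
\]
\end{theorem}

\begin{proof}
Say the first observation to be replaced is $Y_1$. Write $h\in H\cG_1\cdots\cG_m$ as $\sum_ih_ig_i$, with $g_i\in\cG_1$ and $h_i\in H\cG_2\cdots\cG_m$. Put $h'=\sum_ih_iL_{B_1}g_i$. Given $(X,Y_2,\dots,Y_m)$, the $h_i$ are constants. So \eqref{eq:sub} gives $\E[\bar fh']=\E[\bar fh]$ and $\E|h'|^2\le\E|h|^2$. Hence the left side is at most $\E\|f\|^2_{(HV_{B_1})\cG_2\cdots\cG_m}$. Induct on $m$, with $HV_{B_1}$ in place of $H$.
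\end{proof}

Applying this to nonuniform priors puts the flow bound in the form \eqref{eq:PW}.

\begin{corollary}\label{cor:KL}
In Theorem~\ref{thm:flow}, let $\Gamma$ be finite and let $\pi$ be the probability that there is an open flow of nonzero charge. Then the channel from $X_u$ to $(X_S,Y)$ has $\etaKL\le\pi$. In particular,
\[
I(X_u;X_S,Y)\le\pi\log|\Gamma| .
\]
\end{corollary}

\begin{proof}
Give $X_u$ an arbitrary law, keep the other labels uniform, and let $f(X_u)$ have mean zero. Let $H$ contain all functions of $X_S$, and let $\cG_e$ contain all functions of $Y_e$. By \eqref{eq:adm}, the maps
\[
L_B\chi_j=U_j\,\chi_j(X_{e^+}-X_{e^-}),\qquad V_B=\operatorname{span}\{\chi_j(X_{e^+}-X_{e^-}):j\in B\},
\]
form a subspace model.

The space $H\prod_eV_{B_e}$ is spanned by the characters of $X$ indexed by $t-\dv j$, with $t\in\hG^S$ and $j$ open. Such a character is orthogonal to $f(X_u)$ unless it is a nontrivial character of $X_u$ alone. In that case $j$ is a flow of nonzero charge. Theorem~\ref{thm:general} therefore gives $\E|\E[f\mid X_S,Y]|^2\le\pi\,\E|f|^2$.

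So the squared maximal correlation is at most $\pi$ for every input law. Its supremum over input laws equals $\etaKL$~\cite{AG}. The last claim follows because $I(X_u;X_S,Y)\le\etaKL H(X_u)$.
\end{proof}

\begin{remark}
By \cite[Theorem~3]{PW}, any edge may first be replaced by an erasure channel that is open with probability $\eta$. Given the erasure pattern, such an edge is noiseless or has uniform noise, and $\hG$ or $\{0\}$, respectively, is admissible. Treating all edges in this way returns \eqref{eq:PW}. One may use contraction coefficients on some edges and other admissible sets on the rest.
\end{remark}

\section{Applications to reconstruction problems}\label{sec:app}

\subsection{Angular synchronization}

Let $\Gamma=\T$. Integrals and densities on $\T$ are with respect to the uniform probability measure. We use Szeg\H{o}'s theorem \cite[Chapter~2]{Simon}: if the absolutely continuous part of a probability measure $\nu$ on $\T$ has density $\nu'$, then
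\begin{equation}\label{eq:szego}
\inf_{n,\,a_1,\dots,a_n}\int\Big|1-\sum_{j=1}^na_j\chi_j\Big|^2d\nu=\exp\int\log\nu' ,
\end{equation}
with the convention $e^{-\infty}=0$.

\begin{theorem}\label{thm:circle}
Let $w_e$ be the density of the absolutely continuous part of the law of $Z_e$, and put
\[
p_e=1-\exp\int\log w_e .
\]
Let $\mu$ be the conditional law of $X_u$ given $(X_S,Y)$. On every finite graph,
\begin{equation}\label{eq:circle}
1-\E\exp\int\log\mu'\ \le\ \perc_p(u,S).
\end{equation}
Consequently $\E\,\TV(\mu,\mathrm{Unif})^2$ and every $I_c$, $c\ne0$, are at most $\perc_p(u,S)$.
\end{theorem}

For a single edge, $\mu$ is a rotated and possibly reflected copy of the noise law, and \eqref{eq:circle} is an equality. So the parameter in \eqref{eq:circle} cannot be lowered for any noise law.

\begin{proof}
Take $A=\{1,2,\dots\}$. We first check that the left side of \eqref{eq:circle} equals $I_A$. Applying \eqref{eq:szego} to $\mu$ gives $1-I_A\ge\E\exp\int\log\mu'$. For the reverse inequality, list the trigonometric polynomials with frequencies in $A$ and coefficients in $\mathbb Q[\mathrm i]$, starting with $0$. For each value of $(X_S,Y)$ use the best of the first $n$, and let $n\to\infty$ by dominated convergence.

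Now grow a set $K$, starting from $K=\{u\}$. While $K\cap S=\emptyset$ and some unexamined edge $e$ has exactly one endpoint in $K$, examine such an edge using Lemma~\ref{lem:onesided}. Take $J$ to be the labels that carry a positive amount out of $K$: the positive integers if $e^-\in K$, and the negative integers if $e^+\in K$. By \eqref{eq:szego} and complex conjugation, $B_e=\Z$ with probability $p_e$ in either case. When this happens, add the other endpoint to $K$. Once the procedure stops, set $B_e=\Z$ on all unexamined edges.

This is the usual exploration of a percolation cluster, so it reaches $S$ with probability $\perc_p(u,S)$. Suppose it does not reach $S$. Then every edge leaving the final set $K$ was examined from its endpoint in $K$ and found closed to positive outflow. Every open labeling thus has net outflow at most $0$ from $K$. A flow of charge $c>0$ has net outflow $c$, so none is open. Theorem~\ref{thm:flow} gives \eqref{eq:circle}.

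Finally, $I_{-c}=I_c\le I_A$ for $c>0$. By Cauchy--Schwarz and Jensen's inequality,
\[
\TV(\mu,\mathrm{Unif})^2\le1-\Big(\int\sqrt{\mu'}\Big)^2\le1-\exp\int\log\mu' .\qedhere
\]
\end{proof}

The bound on $I_c$ passes to infinite graphs by martingale convergence. We give three examples. In each, $p<\etaKL$ at every finite nonzero signal strength, and $p\le(\frac12+o(1))\etaKL$ as the signal strength tends to zero (Appendix~\ref{app:eta}).

\paragraph{Wrapped Cauchy noise.} Here $w(\phi)=(1-r^2)/|1-re^{\mathrm i\phi}|^2$, so $p=r^2=\lambda_1^2$. Thus $I_1\le\perc_{r^2}(u,S)$ on every graph, with equality on paths. This is the exact analogue of the bound for the binary symmetric channel. On $\Z^2$ it rules out synchronization for $r^2\le1/2$, by Kesten's theorem~\cite{Kesten}. Percolation with parameter $\etaKL$ requires $r^2\le1/3$.

\paragraph{Von Mises noise.} Here $w(\phi)=e^{\kappa\cos\phi}/\mathsf I_0(\kappa)$, where $\mathsf I_0$ is the modified Bessel function. The posterior is the XY spin glass on the Nishimori line~\cite{GS}, and $p=1-1/\mathsf I_0(\kappa)$. On $\Z^2$, the averaged squared correlations therefore decay exponentially whenever $\mathsf I_0(\kappa)<2$. This includes all $\kappa\le1.8$.

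\paragraph{Gaussian noise.} Let $Y_e=\sqrt\gamma\,e^{\mathrm i(X_{e^+}-X_{e^-})}+N_e$, with $N_e$ standard complex normal. The modulus $|Y_e|$ is independent of $X$ and has density $2\varrho\, e^{-\varrho^2-\gamma}\mathsf I_0(2\sqrt\gamma\varrho)$. Given $|Y_e|=\varrho$, the argument of $Y_e$ has von Mises noise with $\kappa=2\sqrt\gamma\varrho$. Apply the theorem conditionally on the moduli and average. This gives
\[
p=1-e^{-\gamma}.
\]
On the complete graph $K_n$, synchronization is thus impossible for $n\gamma\le1$. This is the known sharp threshold~\cite{PWBM}, whereas $\etaKL$ gives at best $n\gamma\le\frac12+o(1)$. The present bound also holds on every graph and with unequal $\gamma_e$.

\subsection{Broadcasting on arbitrary trees}\label{sec:tree}

Let $T$ be a locally finite tree with root $\rho$, and let $S_n$ be the set of vertices at depth $n\ge1$. In the broadcast process, $\sigma_\rho$ is uniform, and each child receives its parent's label plus an independent copy of a symmetric noise $Z$. \emph{Reconstruction is possible} if the expected total variation distance between the law of $\sigma_\rho$ given $\sigma_{S_n}$ and the uniform law does not tend to $0$.

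This is the model \eqref{eq:model} with $u=\rho$ and $S=S_n$. Indeed, orient the edges away from $\rho$ and put $\sigma_v=X_v-\sum_eY_e$, summing over the path from $\rho$ to $v$. Then $\sigma$ is a broadcast process with $\sigma_\rho=X_\rho$, and it is independent of $Y$. Moreover $(X_S,Y)$ and $(\sigma_S,Y)$ determine each other.

\begin{theorem}\label{thm:tree}
Let $0<r<1$. Let the noise be cyclic on $\Z_k$, $k\ge2$, or wrapped Cauchy on $\T$. There is a constant $C$, depending only on the group and on $r$, such that for every tree and every $n$,
\[
\tfrac12\,\perc_{r^2}(\rho,S_n)\le I_1\le\sup_{c\ne0}I_c\le C\,\perc_{r^2}(\rho,S_n).
\]
Reconstruction is possible if and only if, in percolation with parameter $r^2$, the root lies in an infinite cluster with positive probability. In particular, this holds for the ferromagnetic three-state Potts model, with $r=\lambda$.
\end{theorem}

\begin{proof}
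The lower bound is the linear estimator of~\cite{EKPS}. For a probability measure $\nu$ on $S_n$, put $g=r^{-n}\sum_v\nu(v)\chi_1(\sigma_v)$. Then $\E[g\,\overline{\chi_1(\sigma_\rho)}]=1$ and
\[
\E|g|^2=\mathcal E(\nu):=\sum_{v,v'}\nu(v)\nu(v')\,r^{-2|v\wedge v'|},
\]
where $|v\wedge v'|$ is the depth of the last common ancestor. Hence $I_1\ge1/\min_\nu\mathcal E(\nu)$. Lyons~\cite{Lyons} proved that $\perc_{r^2}(\rho,S_n)\le2/\min_\nu\mathcal E(\nu)$, which gives the first inequality.

Write $\TV$ for the distance between the posterior and the uniform law. We always have $I_1\le2\E\TV$, and on $\Z_k$ we have $4\E\TV^2\le\sum_{c\ne0}I_c$. So on $\Z_k$ the criterion follows from the displayed bounds. On $\T$, the upper bound and the criterion follow from Theorem~\ref{thm:circle}. It remains to prove the upper bound on $\Z_k$. We discard everything below depth $n$.

\medskip\noindent\emph{Step 1: a subadditive function of sets.}
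Put $s=\sqrt r$. Let $B$ be the set of Lemma~\ref{lem:cuts} for cyclic noise with parameter $s$. It has the same law as $-B$. Also $\PP[j\in B]=r^{|j|}$ and $\beta:=\PP[B=\Z_k]>0$. For $0\le i\le j\le k/2$, \eqref{eq:pair} gives $\PP[i,j\in B]=\PP[j\in B]$. Hence
\begin{equation}\label{eq:nest}
j\in B\ \Longrightarrow\ i\in B\qquad\text{almost surely, for } 0\le i\le j\le k/2 .
\end{equation}
Let $H^+=\{1,\dots,\lfloor k/2\rfloor\}$ and $H^-=-H^+$. For a set $R\subset\Z_k$ containing $0$, define
\[
\xi(R)=\tfrac12\one\{R\text{ meets }H^+\}+\tfrac12\one\{R\text{ meets }H^-\}.
\]
Then $\xi(R)=0$ if $R=\{0\}$, and $\frac12\le\xi(R)\le1$ otherwise. We have
\begin{equation}\label{eq:xi}
\xi(R+R')\le\xi(R)+\xi(R'),\qquad \E\,\xi(B\cap R)\le r\,\xi(R).
\end{equation}
The first inequality is an equality if either set is $\{0\}$, and otherwise its right side is at least $1$. The second holds because, by \eqref{eq:nest}, $B$ meets each of $H^\pm$ with probability $r$.

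\medskip\noindent\emph{Step 2: elimination from the leaves upward.}
Split each edge into two half-edges, each with parameter $s$. This does not change the broadcast process on the original vertices. Add one more half-edge above $\rho$, ending at a new root $\rho'$. The value of $I_c$ at $\rho'$ is $r^{|c|}$ times its value at $\rho$. The \emph{star} of an original vertex $v$ is the set of half-edges at $v$. The stars partition the half-edges.

Starting from \eqref{eq:IQ}, we eliminate stars from the leaves upward using Lemma~\ref{lem:step}. Once the stars of $v$ and of its descendants are gone, they constrain the rest of a flow in only one way: the amount sent toward $v$ must lie in a random set $R_v\ni0$. Since $Q$ is monotone, we may enlarge $R_v$. If $\xi(R_v)=\frac12$, which requires $k\geq3$, we enlarge it to $R^+=\Z_k\setminus H^-$ or to $R^-=\Z_k\setminus H^+$, whichever contains it. This does not change $\xi(R_v)$.

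For $v\in S_n$, use the deterministic admissible set, so that $R_v=\Z_k$. Let $v\notin S_n$ have children with sets $R_1,\dots,R_m$. With one exception, described next, we draw independent copies $B_0,\dots,B_m$ of $B$ for the half-edges of its star. This gives
\begin{equation}\label{eq:rule}
R_v=B_0\cap\sum_{i=1}^m(B_i\cap R_i).
\end{equation}

The exception arises when $k=3$, exactly two of the $R_i$ differ from $\{0\}$, and both equal $R^+=\{0,1\}$ or both equal $R^-$. Suppose $R_1=R_2=R^+$; the other case is the mirror image. Only four labelings of the star can occur. With $\chi=\chi_1$ and $Z_0$ the noise on the half-edge above $v$, their characters are
\[
1,\qquad \phi_1=\chi(Z_0)\chi(Z_1),\qquad\phi_2=\chi(Z_0)\chi(Z_2),\qquad\phi_3=\overline{\chi(Z_0)}\chi(Z_1)\chi(Z_2).
\]
These are unit vectors. The means of $\phi_1,\phi_2,\phi_3$ are $s^2,s^2,s^3$, and $\langle\phi_i,\phi_l\rangle=s^2$ for $i\ne l$. Take events $E_+,E_-$ with
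\[
\PP[E_+]=\frac{2s^4}{1+s^2},\qquad\PP[E_-]=s^6,\qquad\PP[E_+\cap E_-]=\frac{2s^7}{1+s^2}.
\]
Such events exist. Indeed, $2s\le1+s^2$ shows that the third number is at most each of the first two, and that
\[
1-\PP[E_+\cup E_-]=(1-s^3)\Big(1+s^3-\frac{2s^4}{1+s^2}\Big)\ge0 .
\]
Put
\[
U_0=1,\qquad U_1=U_2=\frac{1+s^2}{2s^2}\one_{E_+},\qquad U_3=s^{-3}\one_{E_-}.
\]
Then
\[
\E U_1=s^2,\qquad\E U_3=s^3,\qquad\E U_1^2=\tfrac12(1+s^2),\qquad\E U_1U_3=s^2,\qquad\E U_3^2=1 .
\]
So $(1,U_1,U_3)$ has the same Gram matrix as $(1,\frac12(\phi_1+\phi_2),\phi_3)$. The vector $\phi_1-\phi_2$ is orthogonal to the latter three. Hence \eqref{eq:adm} holds, and Lemma~\ref{lem:step} applies to the whole star. The resulting set $R_v$ contains $1$ on $E_+$ and contains $-1$ on $E_-$. Therefore
\begin{equation}\label{eq:special}
\E\,\xi(R_v)=\frac{r^2}{1+r}+\frac{r^3}2=r^2-\frac{r^3(1-r)}{2(1+r)} .
\end{equation}

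All these rules commute with negation. So each $R_v$ has the same law as $-R_v$, and the sets of siblings are independent. When all stars are gone, we obtain for $c\ne0$
\begin{equation}\label{eq:root}
r^{|c|}I_c\le\PP[c\in R_\rho]\le2\,\E\,\xi(R_\rho).
\end{equation}

\medskip\noindent\emph{Step 3: a saving at each branching.}
Fix $v\notin S_n$ and condition on the numbers $\xi_i=\xi(R_i)$. Put $\tau=r^2\sum_i\xi_i$. Under the rule \eqref{eq:rule}, the inequalities \eqref{eq:xi} give, conditionally on the sets $R_i$,
\begin{equation}\label{eq:chain}
\E[\xi(R_v)\mid B_1,\dots,B_m]\le r\sum_i\xi(B_i\cap R_i),
\end{equation}
and the right side has mean at most $\tau$. Together with \eqref{eq:special}, this shows $\E\,\xi(R_v)\le\tau$. We claim that there is $\epsilon=\epsilon(k,r)\in(0,1]$ such that
\begin{equation}\label{eq:save}
\E\,\xi(R_v)\le\tau-\epsilon\qquad\text{whenever at least two of the $\xi_i$ are nonzero.}
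\end{equation}

Suppose first that $\sum_i\xi_i\ge\frac32$. Choose at most three children whose $\xi_i$ add up to at least $\frac32$. With probability at least $\beta^3$, all of their sets $B_i$ equal $\Z_k$. On this event the right side of \eqref{eq:chain} is at least $3r/2$, while the left side is at most $r$. We save at least $r\beta^3/2$.

Otherwise exactly two of the $\xi_i$ are nonzero, say $\xi_1=\xi_2=\frac12$, and $\tau=r^2$. By symmetry and independence, $R_1=R_2$ with probability $\frac12$. It suffices to find a saving in this case, say for $R_1=R_2=R^+$. If $k=3$, \eqref{eq:special} provides it.

If $k\ge4$, consider the event that $1\in B_i$ and $2\notin B_i$ for both $i=1,2$. It has probability $(r-r^2)^2$. On it, \eqref{eq:nest} gives $B_i\cap R_i=\{0,1\}$, so $R_v=B_0\cap\{0,1,2\}$. This set meets $H^+$ with probability $r$. It can meet $H^-$ only in the element $2$, hence with probability at most $r^2$. So the left side of \eqref{eq:chain} is at most $(r+r^2)/2$, while the right side equals $r$. This proves \eqref{eq:save}.

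\medskip\noindent\emph{Step 4: comparison with percolation.}
Let $M=2/\epsilon$. Still conditioning on the $\xi_i$, we claim that
\begin{equation}\label{eq:rec}
\E\,\xi(R_v)\le M\Big(1-\prod_i\big(1-r^2\xi_i/M\big)\Big).
\end{equation}
If at most one $\xi_i$ is nonzero, the right side equals $\tau$. Otherwise put $\tau'=\min(\tau,2)$. The right side is at least
\[
M(1-e^{-\tau'/M})\ge\tau'-\frac{\tau'^2}{2M}\ge\tau'-\epsilon\ge\min(\tau-\epsilon,1),
\]
and \eqref{eq:rec} follows from \eqref{eq:save} and $\xi\le1$.

Remove the conditioning and put $x_v=\E\,\xi(R_v)/M$. By independence, $x_v\le1-\prod_i(1-r^2x_i)$, where the product is over the children of $v$. Also $x_v\le1$ on $S_n$. The probability that $v$ is joined to $S_n$ within its subtree satisfies the same recursion with equality, and it equals $1$ on $S_n$. By induction, $x_\rho\le\perc_{r^2}(\rho,S_n)$. Now \eqref{eq:root} gives the upper bound with $C=2Mr^{-k/2}$.
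\end{proof}

\begin{remark}
By~\cite{Lyons}, the criterion is equivalent to positivity of the capacity of the boundary of $T$ for the kernel $r^{-2|v\wedge v'|}$. On a Galton--Watson tree with any offspring law of finite mean $d$, reconstruction is almost surely impossible when $dr^2\le1$, because the open cluster of the root is then a branching process that dies out.
\end{remark}

\subsection{Synchronization with $k$ labels}

We return to general graphs. Only the one-point probabilities in \eqref{eq:pair} are needed here.

\begin{proposition}\label{prop:k}
Let $G$ have maximum degree $\Delta$, and let the noise on $\Z_k$ be Potts with parameter $0<\lambda<1$. Let $D$ be the distance from $u$ to $S$. Then
\[
I(X_u;X_S,Y)\le(k-1)\,\theta^{D}\log k,\qquad
\theta=\frac{(1+(k-1)\lambda^2)^\Delta-(1-\lambda^2)^\Delta}{k}.
\]
In particular, $\theta<1$ whenever $\Delta(k-1)\lambda^2\le\log k$.
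\end{proposition}

\begin{proof}
Draw the sets $B_e$ independently by Lemma~\ref{lem:cuts}. By Corollary~\ref{cor:KL}, it suffices to show that an open flow of a given charge $c\ne0$ exists with probability at most $\theta^D$.

Uncover such a flow in steps. The \emph{deficit} of a vertex $v\notin S$ is $c\one\{v=u\}$ minus the divergence at $v$ of the labels uncovered so far. At each step, take the first vertex, in a fixed order, with nonzero deficit, and uncover all its remaining edges. Its deficit is zero from then on.

The vertex treated at step $i$ is within distance $i-1$ of $u$. So after $i<D$ steps no uncovered edge touches $S$, the deficits sum to $c\ne0$, and another step is possible. Thus there are at least $D$ steps.

The labels uncovered so far determine the next vertex and its deficit $a\neq0$. The $d\le\Delta$ new labels must have signed sum $a$. Each nonzero label is open with probability $\lambda^2$, independently over edges. By Fourier inversion, the sum of the probabilities of all possible new labelings is
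\[
\sum_{j_1+\dots+j_d=a}\lambda^{2\#\{i:\,j_i\ne0\}}=\frac{(1+(k-1)\lambda^2)^d-(1-\lambda^2)^d}{k}\le\theta .
\]
A union bound over the labels uncovered in the first $D$ steps gives $\theta^D$.
\end{proof}

\begin{remark}
Suppose $k\lambda\le1$. Then $\etaKL\ge k\lambda^2/3$ by Appendix~\ref{app:eta}. On a regular tree, \eqref{eq:PW} therefore gives decay only if $(\Delta-1)k\lambda^2\le3$. Proposition~\ref{prop:k} gains a factor of order $\log k$.

This order is optimal. On the $b$-ary tree, estimate each label by the plurality of the estimates at its children, breaking ties uniformly. Suppose those estimates are Potts channels with parameter at least $\frac12$. Each child then votes for the true label with probability $P_1\le2/k$, and for each other label with probability $P_0\le P_1-\lambda/2$. By the Chernoff bound, the vote fails with probability at most
\[
k\big(1-(\sqrt{P_1}-\sqrt{P_0})^2\big)^b\le ke^{-bk\lambda^2/32}.
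\]
If $bk\lambda^2\ge32\log(4k)$, this is at most $\frac14$, so the new estimate again has parameter at least $\frac12$. By induction, reconstruction is possible.
\end{remark}

\appendix

\section{Contraction coefficients of the channels above}\label{app:eta}

If two inputs of a channel have output densities $P$ and $P'$, then \cite[Appendix~A]{PW}
\[
\etaKL\ge\int\frac{(P-P')^2}{2(P+P')}=1-\int\frac{2PP'}{P+P'} .
\]
For Potts noise, any two inputs give $\etaKL\ge k\lambda^2/(2+(k-2)\lambda)$. On the circle we use antipodal inputs.

For wrapped Cauchy noise, $2PP'/(P+P')$ is the constant $(1-r^2)/(1+r^2)$. So $\etaKL\ge2r^2/(1+r^2)>r^2$.

For von Mises noise,
\[
\etaKL\ge1-\frac1{\mathsf I_0(\kappa)}\int\frac{1}{\cosh(\kappa\cos\phi)}\ >\ 1-\frac1{\mathsf I_0(\kappa)} .
\]
As $\kappa\to0$, the middle and right expressions are asymptotic to $\kappa^2/2$ and $\kappa^2/4$. Numerically, the middle one already exceeds $\frac12$ at $\kappa=1.3$.

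For Gaussian noise, averaging the middle expression over the modulus gives $\etaKL>1-e^{-\gamma}$, and $\etaKL\ge(2-o(1))\gamma$ as $\gamma\to0$.

\section{Comparison with earlier work, and limits of the method}\label{app:comp}

\paragraph{Technique.} Replacing one edge at a time is the strategy of~\cite{PW,AB}. Passing from characters to flows is the classical high-temperature expansion of abelian spin systems. Bounding a correlation by the norm of a projection is familiar from low-degree estimation~\cite{SW}. The hypothesis of Lemma~\ref{lem:cuts} is the standard cut decomposition of an $\ell_1$ metric~\cite{DL}. The new ingredient is the comparison \eqref{eq:adm} with random sets that need not be subgroups. Such sets do not describe any erasure channel.

\paragraph{Trees.} For $k=2$, Theorem~\ref{thm:tree} is due to Evans, Kenyon, Peres and Schulman~\cite{EKPS} and, on critical trees, to Pemantle and Peres~\cite{PP}. For $k=4$, cyclic noise is a product of two binary channels, so that case also follows from their work.

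For three states, sharpness of the Kesten--Stigum bound $d\lambda^2=1$ was predicted by M\'ezard and Montanari~\cite{MM}. Sly~\cite{Sly} and Mossel, Sly and Sohn~\cite{MSS} proved it for large degree. OpenAI~\cite{OAI3} proved it for regular and Poisson trees of every degree, for both signs of $\lambda$. For the ferromagnetic four-state Potts channel on bounded-degree trees, \cite{OAI4} gives a criterion in terms of an $L^3$ capacity. To our knowledge, Theorem~\ref{thm:tree} is new for $k=3$ on general trees, for $k\ge5$, and for the circle.

For the $k$-state Potts channel on trees, see Gu and Polyanskiy~\cite{GP}. The point of Proposition~\ref{prop:k} is that it allows arbitrary cycles.

\paragraph{Limits.} One might hope that Theorem~\ref{thm:flow} holds with $\PP[j\in B]=|\lambda_j|^2$ for every noise law. This is false. Let $Z$ be uniform on $\{1,2\}\subset\Z_3$, so that $\lambda_{\pm1}=-\frac12$, and join $u$ to a vertex of $S$ by two parallel edges. With probability $\frac12$ the observations determine $X_u$, and otherwise they leave two values. So $I_1=\frac12+\frac18=\frac58$. But independent sets with $\PP[1\in B]=\PP[-1\in B]=\frac14$ carry a flow of charge $1$ with probability at most $\frac7{16}+\frac1{16}=\frac12$.

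Nor can flows always be replaced by paths with parameter $\max_{j\ne0}|\lambda_j|^2$, since the Kesten--Stigum bound is not sharp for the Potts channel with $k\ge5$~\cite{Sly}.

Three questions are left open. We do not treat the antiferromagnetic three-state channel on general trees. For cyclic noise with $3\le k<\infty$, we obtain a comparison with ordinary $r^2$-percolation only on trees; on general graphs our bound is in terms of flows. Finally, the subadditivity conjecture of~\cite{AB19} for asymmetric binary channels is not addressed here.

\end{document}
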